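\documentclass[aps,prb,onecolumn,amsmath,amssymb]{revtex4-2}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Exact Localization Length and Mobility Edge in the Double Scaling Limit of N-Orbital Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wegner's models with $N$ orbitals per site conduct when $N\to\infty$ at fixed hopping $K$, but localization survives if $K$ is reduced as $N$ grows. We solve this double scaling limit on the chain and on the Bethe lattice, for the site-diagonal-disorder model and the gauge invariant model, with orthogonal or unitary symmetry. At an energy $E$ inside the band the only parameter is $g=NK^2(4-E^2)$. On the chain we prove that the localization length $\xi$ obeys $2/\xi=\int_0^\infty F(\tau)e^{-g\tau}d\tau/\tau+o(1)$, where $F$ is the spectral form factor of random matrix theory. In particular, at fixed $NK$ the localization length tends to zero as $2/\ln N$, and not to the positive constant suggested by earlier numerical work. On the Bethe lattice of any branching number we prove an Anderson transition and locate it exactly: for large $N$ the spectrum is pure point where $g<g_c$ and purely absolutely continuous where $g>g_c$. Both results follow from the fact that the logarithm of the Green's function, measured in a suitable norm, becomes a random walk with an explicit step distribution.
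\end{abstract}

\maketitle

\section{The Site-Diagonal-Disorder and Gauge Invariant Models}

We study two models introduced by Wegner \cite{Wegner}. Each site $x$ of a graph carries $N$ orbitals and an $N\times N$ on-site Hamiltonian $V_x$. The $V_x$ are independent, with density proportional to $\exp(-\frac{\beta N}{4}\tr V^2)$, so that an isolated site has the semicircular band $[-2,2]$. In the orthogonal class $\beta=1$ and the entries lie in $\FF=\mathbb R$. In the unitary class $\beta=2$ and $\FF=\mathbb C$. Throughout, a Hermitian matrix is understood to have entries in $\FF$. The full Hamiltonian has blocks
\begin{equation}
H_{xx}=V_x,\qquad H_{xy}=K\,W_{xy}=H_{yx}^*\quad\text{for neighboring }x,y .
\end{equation}
In the site-diagonal-disorder model, also called the block Anderson model, $W_{xy}$ is the identity. In the gauge invariant model the entries of the $W_{xy}$ are independent standard Gaussians in $\FF$, divided by $\sqrt N$. We treat both models together.

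At fixed $K$ there is no localized phase in the limit $N\to\infty$ \cite{Wegner,KP}. Sacksteder \cite{Sack} proposed a double scaling limit in which $K$ decreases with $N$. From transfer matrix data for the site-diagonal-disorder chain he concluded that $\xi$ has a finite and non-zero limit at fixed $NK$, and from a non-rigorous analysis of a functional integral he argued that an Anderson transition can survive a double scaling limit. On the rigorous side, Peled, Schenker, Shamis and Sodin \cite{PSSS} proved localization on $\mathbb Z^d$ when $NK^2$ is below a small constant.

Our purpose is to solve the double scaling limit. The parameter which controls it is
\begin{equation}
g=NK^2(4-E^2),
\end{equation}
the dimensionless tunneling conductance between neighboring sites. Section \ref{sec:chain} gives the localization length of the chain as an explicit function of $g$. Section \ref{sec:tree} gives the position of the mobility edge on the Bethe lattice. After discussing these results in section \ref{sec:disc}, we prove them in sections \ref{sec:walk} and \ref{sec:phases}. The appendices contain the single-site random matrix theory.

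The closest rigorous results on the chain concern the order of magnitude of $\xi$. Following Refs.~\cite{TYY,Drogin}, Yin \cite{Yin} showed that eigenvectors of the unitary site-diagonal-disorder chain extend over $\max(1,NK^2)$ sites, up to factors $N^{\pm\epsilon}$. Such bounds do not resolve the dependence on $g$ when $g$ is of order one. Exact Lyapunov exponents have been obtained for a different system, a continuum wire with matrix white noise \cite{Grabsch}. On trees, Klein and Sadel \cite{KS} proved absolutely continuous spectrum for matrix potentials at weak disorder, and Shamis \cite{Shamis} extended to GOE potentials the delocalization criterion of Aizenman and Warzel \cite{AW}. Aggarwal and Lopatto \cite{AL} located the mobility edge for one orbital per site at large branching number. Here the branching number is arbitrary, and the large parameter is $N$. In the physics literature, the critical coupling of the supersymmetric sigma model on the Bethe lattice was computed by Efetov \cite{Efetov} and Zirnbauer \cite{Zirn} by linear stability analysis \cite{AAT}. In the unitary class our threshold is the one they found. What we add is a proof that it separates the two spectral types of the Hamiltonian itself.

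\section{The localization length of the chain when $NK^2$ is kept fixed}\label{sec:chain}

Let $G_n=(H_{[1,n]}-E)^{-1}$ be the Green's function of a chain with $n$ sites. The localization length, in units of the lattice spacing, is given by
\begin{equation}\label{eq:xi}
\frac1\xi=-\lim_{n\to\infty}\frac1n\ln\|G_n(n,1)\| .
\end{equation}
This almost sure limit is the smallest nonnegative Lyapunov exponent of the transfer matrices \cite{BL}. Our proof bounds the upper and lower limits in Eq.~(\ref{eq:xi}) directly and does not use that identification.

The spectral form factors of the two symmetry classes are \cite{Mehta}
\begin{equation}
F_2(\tau)=\min(\tau,1),\qquad
F_1(\tau)=\begin{cases}2\tau-\tau\ln(1+2\tau),&\tau\le1,\\ 2-\tau\ln\frac{2\tau+1}{2\tau-1},&\tau\ge1.\end{cases}
\end{equation}

\begin{theorem}\label{thm:chain}
Fix $E_0<2$ and $\lambda_0<\infty$. In both models and both symmetry classes, as $N\to\infty$,
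\begin{equation}\label{eq:main}
\frac2\xi=\int_0^\infty F_\beta(\tau)\,e^{-g\tau}\,\frac{d\tau}{\tau}+o(1),
\end{equation}
uniformly for $|E|\le E_0$ and $0<NK^2\le\lambda_0$.
\end{theorem}

In the unitary class the integral equals $\int_g^\infty(1-e^{-t})\,t^{-2}dt$. In both classes the limiting localization length increases continuously from $0$ to $\infty$ with $g$, and behaves as $\beta g$ at large $g$. At small $g$, splitting the integral at $\tau=1$ shows that it equals
\begin{equation}\label{eq:smallg}
\ln(1/g)+c_\beta-\gamma+o(1),\qquad c_1=2-\ln2,\quad c_2=1,
\end{equation}
where $\gamma$ is Euler's constant.

\section{The mobility edge of the Bethe lattice when $NK^2$ is kept fixed}\label{sec:tree}

Let $(x_j)$ be the bulk limit of the GOE or GUE eigenvalues (the sine process), scaled to have density $1/\pi$. Let $\varphi_j$ be independent standard Gaussians in $\FF$, with $\EE|\varphi_j|^2=1$, independent of $(x_j)$. Define
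\begin{equation}\label{eq:Y}
Y_g=\sum_j\frac{\kappa\,|\varphi_j|^2}{x_j^2+\kappa^2},\qquad \kappa=\frac g4,\qquad\qquad \Upsilon(g)=\EE\sqrt{Y_g}.
\end{equation}
The variable $Y_g$ has mean one. It is the local density of states of a single site with uniform absorption, which has been studied in Refs.~\cite{EP,Been,SSF}. Appendix \ref{app:Y} proves the properties that we need.

\begin{lemma}\label{lem:Y}
\begin{enumerate}
\item[(i)] $-\EE\ln Y_g$ equals the integral in Eq.~(\ref{eq:main}).
\item[(ii)] $\inf_{s\ge0}\EE Y_g^s=\Upsilon(g)$.
\item[(iii)] For $0<s<1$, $\EE Y_g^s$ is continuous and increases strictly from $0$ to $1$ as $g$ goes from $0$ to $\infty$.
\item[(iv)] For $\beta=2$, with $a=g/2$ and with $\mathsf K_\nu$ the modified Bessel function,
\begin{equation}\label{eq:Ups}
\Upsilon(g)=\sqrt{\frac{2a}{\pi}}\left[\Big(\cosh a-\frac{\sinh a}{2a}\Big)\mathsf K_0(a)+\sinh a\;\mathsf K_1(a)\right].
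\end{equation}
\end{enumerate}
\end{lemma}

Consider the Bethe lattice in which every site has $b+1$ neighbors, with $b\ge2$. By part (iii) there is a unique $g_c=g_c(\beta,b)$ with
\begin{equation}
b\,\Upsilon(g_c)=1 .
\end{equation}
For example, Eq.~(\ref{eq:Ups}) gives $g_c\approx0.136$ for $\beta=b=2$.

\begin{theorem}\label{thm:tree}
Let $NK^2\to\lambda\in(0,\infty)$ as $N\to\infty$, and let $I\subset(-2,2)$ be a compact interval. In both models and both symmetry classes the following hold for every sufficiently large $N$.
\begin{enumerate}
\item[(i)] If $\lambda(4-E^2)<g_c$ on $I$, then almost surely $H$ has only pure point spectrum in $I$.
\item[(ii)] If $\lambda(4-E^2)>g_c$ on $I$, then almost surely $I$ lies in the spectrum of $H$, and the spectrum in $I$ is purely absolutely continuous.
\end{enumerate}
\end{theorem}

Thus a conducting phase opens at the band center when $\lambda$ passes $g_c/4$, and its mobility edges are at $\pm E_c$ with
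\begin{equation}
E_c=\sqrt{4-g_c/\lambda}.
\end{equation}

\section{Discussion of the Results}\label{sec:disc}

Theorem \ref{thm:chain} is uniform as $g\to0$, so it includes the limit where $NK$ is fixed. There Eq.~(\ref{eq:smallg}) gives
\begin{equation}\label{eq:NK}
\frac2\xi=\ln N-\ln\big[(NK)^2(4-E^2)\big]+c_\beta-\gamma+o(1).
\end{equation}
The chain is localized in this limit, as Ref.~\cite{Sack} asserts, but $\xi$ tends to zero. The upper bound $\xi=O(1/\ln N)$ can already be deduced from Ref.~\cite{PSSS}. The positive limits reported in Ref.~\cite{Sack} come from fitting polynomials in $N^{-1/2}$, which cannot follow a logarithm beyond the range of the data. Within that range there is no conflict. Table \ref{tab} evaluates the published fits at the largest size used there and compares them with Eq.~(\ref{eq:main}), which has no adjustable parameter. They differ by less than two percent.

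\begin{table}[h]
\caption{The localization length at $N=192$ and $E=0$, from the fitting polynomials of Ref.~\cite{Sack} and from Eq.~(\ref{eq:main}) without its error term.}\label{tab}
\begin{tabular}{|c|c|c|c|c|c|}\hline
$NK$ & $g$ & Unitary fit & Eq.~(\ref{eq:main}), $\beta=2$ & Orthogonal fit & Eq.~(\ref{eq:main}), $\beta=1$\\ \hline
1 & $1/48$ & 0.47 & 0.46 & 0.44 & 0.43\\ \hline
2 & $1/12$ & 0.68 & 0.68 & 0.62 & 0.61\\ \hline
3 & $3/16$ & 0.92 & 0.91 & 0.81 & 0.80\\ \hline
\end{tabular}
\end{table}

In the gauge invariant model of Ref.~\cite{Sack} the symbol $K$ measures the variance of the hopping, which is our $K^2$. The scaling advocated there for that model is therefore the one which we solve.

Arenz and Zirnbauer \cite{AZ} have argued that Wegner models in high dimension can have a phase with singular continuous spectrum. For the models studied here, on any compact part of the open band, Theorem \ref{thm:tree} confines such a phase to a window around $g=g_c$ whose width vanishes as $N\to\infty$.

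\section{Random Walk Formulation of the Two Models}\label{sec:walk}

From now on $|E|\le E_0<2$ and $0<NK^2\le\lambda_0$. Constants $C,c>0$ may depend on $E_0,\lambda_0,b$ but on nothing else, unless indicated. The symbol $\|\cdot\|$ is the Euclidean or operator norm, $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm, and $\Rightarrow$ is convergence in law. We use the standard fact that each fixed moment of $\|V\|$ and $\|W\|$ is bounded uniformly in $N$. We set
\begin{equation}
m=\tfrac12\big(-E+i\sqrt{4-E^2}\big),\qquad \mu=\im m,
\end{equation}
so that $|m|=1$, $m+\bar m=-E$ and $g=4\mu^2NK^2$.

We repeatedly use Theorem 1 of Aizenman, Peled, Schenker, Shamis and Sodin \cite{APSSS}. For every deterministic Hermitian $A$, every unit vector $u$ and every $t>0$,
\begin{equation}\label{eq:APSSS}
\PP\big(\|(V-A)^{-1}u\|\ge t\sqrt N\big)\le C/t,\qquad
\PP\big(\|(V-A)^{-1}\|_\HS\ge tN\big)\le C/t .
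\end{equation}
For $\beta=1$ it extends to complex $u$ by separating real and imaginary parts.

\subsection{Adding One Site}

On a graph without loops, the Green's function between two sites is a product of one factor for each site on the path between them. As we move along the path we carry a vector $v\in\FF^N\setminus\{0\}$, together with the Hermitian self-energy $A$ of the sites already passed. One step replaces $(A,v)$ by
\begin{equation}\label{eq:step}
A^+=K^2W^*\Gamma W,\qquad v^+=KW^*\Gamma v,\qquad\text{where}\quad\Gamma=(V-E-A-B)^{-1}.
\end{equation}
Here $B$ is the self-energy of the side branches, and $V,W,B$ are independent of each other and of $(A,v)$. On the chain $B=0$. On the Bethe lattice $B$ is a sum of at most $b+1$ outputs $A^+$ of other steps.

Conditioning on $W$ and $B$ in Eq.~(\ref{eq:APSSS}) shows that, for any $A$ and any fixed unit vector $u$,
\begin{equation}\label{eq:tight}
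\PP(\|A^+\|_\HS>t)\le C/t,\qquad \PP(\|A^+u\|>tN^{-1/2})\le C/t .
\end{equation}
Hence $B$ obeys the same two bounds, with a larger constant.

The self-energy $A$ has eigenvalues of order one, and $v$ is strongly correlated with their eigenvectors. This makes the growth of $\|v\|$ depend on the past. The dependence disappears in the norm
\begin{equation}\label{eq:norm}
\|v\|_A=\|(A-\bar m)^{-1}v\|,\qquad\text{which satisfies}\qquad \frac{\|v\|}{1+\|A\|}\le\|v\|_A\le\frac{\|v\|}{\mu}.
\end{equation}
We call
\begin{equation}
R=\|v^+\|_{A^+}^2\big/\|v\|_A^2
\end{equation}
the growth factor of the step. To include small $g$ we write $Z_g=Y_g/g=\frac14\sum_j|\varphi_j|^2/(x_j^2+g^2/16)$. The last expression is finite, continuous and decreasing for all $g\ge0$.

\begin{proposition}\label{prop:step}
Let $A$ and $v$ be deterministic.
\begin{enumerate}
\item[(a)] For $0<s<1/2$ we have $\EE\|\Gamma v\|^{2s}\le C_sN^s\|v\|_A^{2s}$ and $\EE(R/g)^s\le C_s$.
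\item[(b)] If $y\ge1$ and $\|A\|_\HS\le y^{1/4}/2$, then $\PP(R/g<cy^{-8})\le Cy^{-1/4}$.
\item[(c)] Let $N\to\infty$ in such a way that $E$ converges and $g\to g_*\ge0$. For each fixed $\Lambda$, $R/g\Rightarrow Z_{g_*}$ uniformly over $\|A\|_\HS\le\Lambda$, over $v$, and over the side branches.
\end{enumerate}
\end{proposition}

\begin{proof}
Normalize $v$ so that $u=(A-\bar m)^{-1}v$ is a unit vector.

(a) Substituting $A=V-E-B-\Gamma^{-1}$ gives $\Gamma v=-u+\Gamma(V-B+m)u$. By Eq.~(\ref{eq:APSSS}), $\EE\|\Gamma w\|^{2s}\le C_sN^s\|w\|^{2s}$ for fixed $w$, also conditionally on $B$. This handles $\Gamma u$. It also handles $\Gamma Bu$, because $\EE\|Bu\|^{2s}\le C_s$ by Eq.~(\ref{eq:tight}). For $\Gamma Vu$ write $V=(V_1+V_2)/\sqrt2$ with independent copies $V_1,V_2$ of $V$. We bound $\Gamma V_1u$ by conditioning on $V_1$ and applying Eq.~(\ref{eq:APSSS}) to $V_2$, and we bound $\Gamma V_2u$ symmetrically. This proves the first estimate. The second follows because Eq.~(\ref{eq:norm}) gives $R/g\le C\|W\|^2\|\Gamma v\|^2/N$.

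(b) By Eq.~(\ref{eq:norm}),
\[
\frac Rg\ge\frac{\|W^*\Gamma v\|^2}{4N(1+\|A^+\|)^2\|v\|^2}.
\]
Outside an event of probability $Cy^{-1/4}$, Eq.~(\ref{eq:tight}) gives $\|A+B\|_\HS\le y^{1/4}$ and $\|A^+\|\le y$, Lemma \ref{lem:tails}(ii) of Appendix \ref{app:site} gives $\|\Gamma v\|^2\ge cNy^{-5}\|v\|^2$, and the Gaussian estimate (\ref{eq:smallball}) gives $\|W^*\Gamma v\|^2\ge\|\Gamma v\|^2/y$. Combining these proves (b).

(c) Suppose first that $W=I$. Since $1/\bar m=m$, we have the exact identity
\begin{equation}\label{eq:absorb}
\|v^+\|_{A^+}=\|(K^2\Gamma-\bar m)^{-1}K\Gamma v\|=K\,\|(V-A-B-E-K^2m)^{-1}v\| .
\end{equation}
In other words, the new norm adds an absorption $K^2\mu$, which is on the scale of the level spacing. We also have
\[
(A+B-\bar m)^{-1}v=u-(A+B-\bar m)^{-1}Bu,
\]
so $\|v\|_{A+B}\to1$ in probability by Eq.~(\ref{eq:tight}). The norm $\|A+B\|_\HS$ is bounded in probability. We may therefore condition on $B$ and apply Lemma \ref{lem:univ} of Appendix \ref{app:site}, with $A+B$ in place of $A$ and with $z=E+K^2m$. This gives $R/g\Rightarrow Z_{g_*}$. The convergence is uniform because that lemma applies to arbitrary sequences.

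For Gaussian $W$, let $A'=K^2\Gamma$ and $u'=(A'-\bar m)^{-1}K\Gamma v$. Then $\|u'\|$ is the quantity in Eq.~(\ref{eq:absorb}), and
\[
(A^+-\bar m)^{-1}v^+=W^*u'+(A^+-\bar m)^{-1}W^*A'(1-WW^*)u' .
\]
The matrix $W$ is independent of $(A',u')$. Hence $\|W^*u'\|/\|u'\|\to1$ in probability, and Wick's formula bounds the conditional mean of $\|A'(1-WW^*)u'\|^2$ by $C\|A'\|_\HS^2\|u'\|^2/N$. Since $\|A'\|_\HS$ and $\|W\|$ are bounded in probability, $\|v^+\|_{A^+}/\|u'\|\to1$ in probability.
\end{proof}

By Eq.~(\ref{eq:tight}), each step returns a self-energy to which part (c) applies with high probability. Induction therefore shows that, for $g_*>0$ and any fixed number $n$ of consecutive steps,
\begin{equation}\label{eq:walk}
(R_1,\dots,R_n)\Rightarrow n\text{ independent copies of }Y_{g_*},
\end{equation}
uniformly over initial data with $\|A\|_\HS\le\Lambda$. So $\ln\|v\|_A^2$ becomes a random walk with steps $\ln Y_{g_*}$.

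\subsection{The Infinite Chain}

To prove Theorem \ref{thm:chain} we must take $n\to\infty$ before $N\to\infty$. Start from $A_0=0$ and a unit vector $v_0$, and iterate Eq.~(\ref{eq:step}) with $V=V_j$ and $W=W_{j,j+1}$. The Schur complement formula gives
\[
G_n(n,1)v_0=\pm\Gamma_nv_{n-1},\qquad \ln\|v_n\|_{A_n}^2=\sum_{j=1}^n\ln R_j .
\]
At fixed $N$, the quantities $\|A_n\|$, $\|\Gamma_n\|$ and $\|\Gamma_n^{-1}\|$ have tails $O(1/t)$ uniformly in $n$. By the Borel--Cantelli lemma and Eq.~(\ref{eq:norm}), almost surely
\begin{equation}\label{eq:sum}
2\ln\|G_n(n,1)v_0\|=\sum_{j<n}\ln R_j+o(n).
\end{equation}

Let $\mathcal F_j$ be generated by the first $j$ steps, and condition on $\mathcal F_{j-2}$. Whatever the past, $A_{j-1}$ obeys Eq.~(\ref{eq:tight}). Parts (a) and (b) of Proposition \ref{prop:step} then show that $\ln(R_j/g)$ has uniformly exponential tails. Part (c) shows that $R_j/g\Rightarrow Z_{g_*}$ along every sequence on which $E$ converges and $g\to g_*$. The function $\EE\ln Z_g$ is finite and continuous on $[0,\infty)$, by monotone convergence, Lemma \ref{lem:Y}(i) and Eq.~(\ref{eq:smallg}). By compactness of the parameter range,
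\[
\big|\EE[\ln(R_j/g)\mid\mathcal F_{j-2}]-\EE\ln Z_g\big|\le\epsilon_N,
\]
where $\epsilon_N\to0$ does not depend on $j\ge2$, $E$, $K$ or the past.

For even $j$, and separately for odd $j$, the variables $\ln R_j-\EE[\ln R_j\mid\mathcal F_{j-2}]$ are martingale differences with bounded variance. Their averages tend to zero almost surely. Every limit point of $n^{-1}\sum_{j<n}\ln R_j$ therefore lies within $\epsilon_N$ of $\ln g+\EE\ln Z_g=\EE\ln Y_g$. Applying Eq.~(\ref{eq:sum}) to the $N$ basis vectors gives the same statement for $2n^{-1}\ln\|G_n(n,1)\|$. Lemma \ref{lem:Y}(i) now yields Theorem \ref{thm:chain}. \qed

\section{Two Phases on the Bethe Lattice}\label{sec:phases}

In this section we prove Theorem \ref{thm:tree}. Almost surely $H$ is essentially self-adjoint on finitely supported vectors. Indeed, the edges on which $\|W\|$ exceeds a large constant form only finite clusters, so $H$ is a direct sum of finite matrices plus a bounded operator.

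Choose a root $o$. For $x\ne o$, let $KW_x$ be the block of $H$ joining $x$ to its parent, and let $\Gamma_x(z)$ be the Green's function at $x$ of the subtree consisting of $x$ and its descendants. Then
\begin{equation}\label{eq:rec}
\Gamma_x=\Big(V_x-z-\sum_{y}A_y\Big)^{-1},\qquad L_x=KW_x^*\Gamma_x,\qquad A_x=KL_xW_x,
\end{equation}
where $y$ runs over the children of $x$. The same formula for $\Gamma_o$ gives $G(o,o)$. If $o,x_1,\dots,x_n=x$ is a path, then $G(o,x)=\pm\Gamma_oL_{x_1}\cdots L_{x_n}$. These identities also hold in finite subtrees, almost surely at any fixed real $z$.

\subsection{The Localized Phase}

We use the fractional moment method \cite{AM}. Under the hypothesis of part (i), Lemma \ref{lem:Y}(iii) and continuity in $s$ allow us to choose $s<1/2$ and constants $\theta_0,\theta$ with
\[
\sup_{E\in I}\EE Y^s_{\lambda(4-E^2)}<\theta_0<\theta<1/b .
\]
Proposition \ref{prop:step}(a), applied also with a slightly larger exponent, and H\"older's inequality with Eq.~(\ref{eq:tight}) give, for all $(A,v)$,
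\[
\EE R^s\le C_1,\qquad \EE\big[R^s\,\mathbf 1(\|A^+\|_\HS>\Lambda)\big]\le\epsilon(\Lambda),
\]
where $\epsilon(\Lambda)\to0$ as $\Lambda\to\infty$. Put $D=\max(1,C_1/\theta_0)$ and fix $\Lambda$ with $D\epsilon(\Lambda)\le\theta-\theta_0$. By Proposition \ref{prop:step}(c) and uniform integrability, for large $N$ we have $\EE R^s\le\theta_0$ whenever $E\in I$ and $\|A\|_\HS\le\Lambda$.

Let $h(A)=1$ if $\|A\|_\HS\le\Lambda$, and $h(A)=D$ otherwise. Then for all $(A,v)$,
\[
\EE[R^sh(A^+)]\le\theta_0h(A)+D\epsilon(\Lambda)\le\theta h(A).
\]
Thus each step multiplies the mean of $\|v\|_A^{2s}h(A)$ by at most $\theta$.

Let $G_\ell$ be the Green's function at energy $E$ of the ball of radius $\ell$ around $o$. For a site $x$ at distance $n$ we start at $x$ with $A=0$, make $n$ steps toward $o$, and bound the last factor $\Gamma_o$ by Proposition \ref{prop:step}(a). For a unit vector $v$ this gives
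\begin{equation}
\EE\|G_\ell(o,x)v\|^{2s}\le C_sN^s\theta^n .
\end{equation}
Since $b\theta<1$, the sum $\sum_x\EE\|G_\ell(o,x)\|_\HS^{2s}$ is bounded uniformly in $\ell$ and $E\in I$. Hence so is $\EE\|G_\ell\delta\|^{2s}$, for each basis vector $\delta$ at $o$.

Let $\nu$ be the spectral measure of $\delta$ for $H$. It is the weak limit of the finite-volume spectral measures, so $\int(t-E)^{-2}d\nu(t)\le\liminf_\ell\|G_\ell\delta\|^2$. By the theorems of Fatou and Fubini, almost surely this integral is finite for almost every $E\in I$. The Simon--Wolff theorem \cite{SW} then says that the spectral measure of $\delta$ is pure point in $I$ for almost every value of the diagonal entry $\langle\delta,H\delta\rangle$. That entry is Gaussian and independent of the others. The site $o$ and the vector $\delta$ are arbitrary, so part (i) follows. \qed

\subsection{The Conducting Phase}

Call $E$ regular if the boundary values $\Gamma_x(E+i0)$ almost surely exist and are finite. Almost every $E$ is regular. At a regular energy the boundary values satisfy Eq.~(\ref{eq:rec}), so they are invertible.

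Following the strategy of Aizenman and Warzel \cite{AW}, we suppose that the boundary values are Hermitian, and reach a contradiction by finding a path along which a small imaginary part is amplified. We start the path from a site where the imaginary part is exceptionally large. This makes the correlations between different paths negligible.

\begin{lemma}\label{lem:nonzero}
Under the hypothesis of Theorem \ref{thm:tree}(ii), for large $N$ and every regular $E\in I$ we have $\PP(\im A_x(E+i0)\neq0)>0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $N\to\infty$ with regular energies $E\in I$ at which all $A_x(E+i0)$ are almost surely Hermitian. We may assume that $E$ converges, so that $g\to g_*>g_c$. Below, $A_x$ without an argument denotes the boundary value. It obeys Eq.~(\ref{eq:tight}), because it is the output of a step.

Let $Y_1,Y_2,\dots$ be independent copies of $Y_{g_*}$. By Cram\'er's theorem and Lemma \ref{lem:Y}(ii),
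\[
\lim_{n\to\infty}\tfrac1n\ln\PP(Y_1\cdots Y_n>2)=\ln\Upsilon(g_*)>-\ln b .
\]
Fix $n$ with $\PP(Y_1\cdots Y_n>2)\ge6b^{-n}$. Fix $\Lambda$ so that the bound $C/\Lambda$ in Eq.~(\ref{eq:tight}) is at most $b^{-n}$, and call $A$ good if $\|A\|_\HS\le\Lambda$. By Eq.~(\ref{eq:walk}) we can now fix an $N$ in our sequence such that $n$ steps from any good $A$ and any $v$ satisfy
\begin{equation}\label{eq:gain}
\PP(R_1\cdots R_n>2\text{ and the final self-energy is good})\ge4b^{-n}.
\end{equation}

For $\eta>0$ define
\[
\sigma_x=\max\{\|q\|_{A_x}^2:\ qq^*\le\im A_x(E+i\eta)\}>0 .
\]
This is the largest eigenvalue of $|A_x-\bar m|^{-1}\im A_x(E+i\eta)\,|A_x-\bar m|^{-1}$. We can therefore choose a maximizer $q_x\in\FF^N$ which depends only on $W_x$ and the subtree at $x$. Put $\sigma_x^*=\sigma_x\mathbf 1(A_x\text{ good})$. All the $\sigma_x^*$ have the same law, and $\PP(\sigma_x^*>0)\ge1/2$. Let $p=b^{-2n}$, and choose $t>0$, depending on $\eta$, with
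\begin{equation}\label{eq:quantile}
\PP(\sigma_x^*>t)\le p\le\PP(\sigma_x^*\ge t).
\end{equation}

Fix a site $w\neq o$, and let $x$ run over its $b^n$ descendants in the $n$-th generation. Using auxiliary independent uniform variables, choose events $\mathcal E_x\subset\{\sigma_x^*\ge t\}$ of probability exactly $p$, each depending only on the data at $x$. These events are independent. Let $\mathcal D_x$ be the event that $\mathcal E_x$ occurs and that the $n$ steps from $(A_x,q_x)$ up to $w$ realize the event in Eq.~(\ref{eq:gain}). Then $\PP(\mathcal D_x)\ge4b^{-n}p$, and $\PP(\mathcal D_x\cap\mathcal D_{x'})\le p^2$ for $x\ne x'$. By inclusion and exclusion,
\begin{equation}\label{eq:union}
\PP\Big(\bigcup_x\mathcal D_x\Big)\ge4p-b^{2n}p^2=3p .
\end{equation}

At $z=E+i\eta$, Eq.~(\ref{eq:rec}) gives $\im A_x(z)=L_x\big(\eta+\sum_y\im A_y(z)\big)L_x^*$. Let $T_x(\eta)$ be the ordered product of the $n$ factors $L$ from $w$ down to the parent of $x$. Iterating the last identity shows that
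\[
\im A_w(z)\ge T_x(\eta)\,q_xq_x^*\,T_x(\eta)^*,\qquad\text{and so}\qquad\sigma_w\ge\|T_x(\eta)q_x\|_{A_w}^2 .
\]
As $\eta\to0$, each $T_x(\eta)$ converges almost surely to the invertible matrix $T_x(0)$. So with probability tending to one, for all $x$,
\[
\sigma_w\ge\tfrac12\|T_x(0)q_x\|_{A_w}^2=\tfrac12R_1\cdots R_n\,\sigma_x .
\]
When this holds, each $\mathcal D_x$ implies $\sigma_w^*>t$. Equation (\ref{eq:union}) then gives $\PP(\sigma_w^*>t)\ge2p$ for small $\eta$, which contradicts Eq.~(\ref{eq:quantile}).
\end{proof}

\subsection{The Absence of Singular Spectrum}

Fix a large $N$ and a regular $E\in I$, and let $r_x$ be the rank of $\im A_x(E+i0)$. Since $L_x$ is invertible, $r_x$ is the rank of $\sum_y\im A_y(E+i0)$. The $b$ summands are independent and nonnegative, and their laws are invariant under unitary conjugation over $\FF$. Their ranges are therefore in general position, and almost surely
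\[
r_x=\min\Big(N,\sum_yr_y\Big).
\]
It follows that $\PP(r_x=0)=\PP(r_x=0)^b$, and Lemma \ref{lem:nonzero} forces $\PP(r_x=0)=0$. The least value $r\ge1$ which $r_x$ takes with positive probability obeys $r=\min(N,br)$. Hence $r=N$.

We finish with the usual spectral averaging argument \cite{SW,JL}. Let $\Sigma=\sum_yA_y$ be the self-energy at $o$. By Fubini's theorem, almost surely $\Sigma(E+i0)$ exists and has positive definite imaginary part for all $E\in I$ outside a Lebesgue null set $\mathcal N$. This set does not depend on $V_o$. Outside $\mathcal N$, the matrix $G(o,o)=(V_o-E-\Sigma)^{-1}$ is finite and has positive definite imaginary part.

Consequently the spectral measure $\nu$ of a basis vector $\delta$ at $o$ has positive density almost everywhere in $I$, and its singular part in $I$ is carried by $\mathcal N$. Spectral averaging says that the integral of $\nu$ over the entry $\langle\delta,H\delta\rangle$ is Lebesgue measure. Hence $\nu(\mathcal N)=0$ almost surely. This proves part (ii) of Theorem \ref{thm:tree}. \qed

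\section{Summary}

We have solved the double scaling limit of Wegner's two $N$-orbital models on the chain and on the Bethe lattice. In this limit each site multiplies the squared Green's function by an independent copy of $Y_g$. The mean of $\ln Y_g$ fixes the localization length of the chain, and equals minus the Laplace transform of $F_\beta(\tau)/\tau$. The mean of $\sqrt{Y_g}$ fixes the Anderson transition of the Bethe lattice. A finite and non-zero localization length requires $NK^2$, and not $NK$, to have a positive limit. Our proofs give no rate of convergence in $N$. They do not cover the band edges, the shrinking window around $g_c$, or lattices with loops.

\appendix

\section{One Site with a Fixed Self-Energy}\label{app:site}

In this appendix $A$ is deterministic and Hermitian, $G(z)=(V-A-z)^{-1}$, and $\re z$ stays in a compact subset of $(-2,2)$. Let $m(z)$ be the root of $m^2+zm+1=0$ in the upper half plane.

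\subsection{Bounds on the Green's Function}

\begin{lemma}\label{lem:local}
Let $\Lambda\ge1$, $\|A\|_\HS\le\Lambda$ and $z=E+iy/N$, with $C\Lambda^2\le y\le N$. Then $s=N^{-1}\tr G(z)$ satisfies $\EE|s-m(z)|^2\le C\Lambda^2/y$. The same holds for a principal minor of order $N-r$, with constants depending on $r$.
\end{lemma}

\begin{proof}
Write $V=\sigma\sum_a\gamma_ae_a$, where $(e_a)$ is an orthonormal basis of the Hermitian matrices, the $\gamma_a$ are standard real Gaussians, and $\sigma^2=2/(\beta N)$. Put $X_a=\tr(e_aG)$ and $\Delta=\sum_a(\gamma_aX_a-\partial_aX_a)$. Two Gaussian integrations by parts give
\[
\EE|\Delta|^2\le\EE\sum_a|X_a|^2+\EE\sum_{a,a'}|\partial_{a'}X_a|^2\le\EE\|G\|_\HS^2+\sigma^2\,\EE\|G\|_\HS^4 .
\]
Direct calculation gives
\[
\frac{\sigma\Delta}N=1+zs+s^2+\frac{\tr AG}{N}+\Big(\frac2\beta-1\Big)\frac{\tr G^2}{N^2}.
\]
For a minor, the $1$ is replaced by $1-r/N$. Since $\|G\|_\HS^2=N^2\im s/y$, we obtain
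\[
\EE|1+zs+s^2|^2\le C\Lambda^2y^{-1}\big(1+\EE|s-m(z)|^2\big).
\]
Now $1+zs+s^2=(s-m(z))(s-1/m(z))$, and $|s-1/m(z)|\ge\im m(z)\ge c$. For $y\ge C\Lambda^2$ the last term on the right can therefore be absorbed on the left.
\end{proof}

We also need a small-ball estimate, of the kind used in Ref.~\cite{APSSS}. If $\varphi_j$ are standard Gaussians in $\FF$, $\alpha_j\in\FF$, $a_j\ge0$ and $\theta>0$, then
\[
\EE e^{-\theta\sum a_j|\varphi_j-\alpha_j|^2}\le\prod_j(1+2\theta a_j/\beta)^{-\beta/2}\le\Big(\theta\sum_ja_j\Big)^{-1/2}.
\]
By Markov's inequality,
\begin{equation}\label{eq:smallball}
\PP\Big(\sum_ja_j|\varphi_j-\alpha_j|^2\le\epsilon\sum_ja_j\Big)\le e\sqrt\epsilon .
\end{equation}

\begin{lemma}\label{lem:tails}
Let $p\in\FF^N$ be a unit vector, $y\ge1$, and $\|A\|_\HS\le y^{1/4}$. Each of the following holds with probability at least $1-Cy^{-1/2}$:
\begin{enumerate}
\item[(i)] $|\langle p,G(E+iy/N)p\rangle|\le y$, provided that $y\le N$;
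\item[(ii)] $\|G(E)p\|^2\ge cNy^{-5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $y$ is large and $p=e_1$. All bounds below hold outside events of probability $Cy^{-1/2}$. Let $y\le N$ and $z=E+iy/N$. The Schur complement formula gives
\[
D:=1/G_{11}=V_{11}-A_{11}-z-\langle\omega,G'\omega\rangle,
\]
where $G'$ is the resolvent of the minor and $\omega$ is the rest of the first column of $V-A$. The vector $\omega$ is a shifted Gaussian with covariance $I/N$, independent of $G'$. Lemma \ref{lem:local} gives $y\|G'\|_\HS^2/N^2\ge c$. Equation (\ref{eq:smallball}) then gives $|\im D|\ge(y/N)\|G'\omega\|^2\ge1/y$, which proves (i).

The same argument applies to $G'$ with the unit vector $\omega/\|\omega\|$. Since $\|\omega\|^2\le Cy^{1/2}$, we get $|D|\le Cy^{3/2}$. Hence $\im G_{11}=|\im D|/|D|^2\ge cy^{-4}$, and
\[
\|G(E)p\|^2\ge\|G(z)p\|^2=(N/y)\im G_{11}\ge cNy^{-5}.
\]
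For $y>N$, part (ii) follows from $\|V\|\le y^{1/4}$ and $\|G(E)p\|\ge\|V-A-E\|^{-1}$.
\end{proof}

For $0\le\eta\le y/N$, the resolvent identity bounds the difference between $\langle p,G(E+i\eta)p\rangle$ and $\langle p,G(E+iy/N)p\rangle$ by $(y/N)\|G(E)p\|^2$. Combining this with part (i), Eq.~(\ref{eq:APSSS}) and polarization, we find:
\begin{equation}\label{eq:entries}
\text{if $\|A\|_\HS$ and $N\im z$ are bounded, each entry of $G(z)$ is bounded in probability, uniformly in $A$ and $N$.}
\end{equation}

\subsection{The Limiting Matrix and Its Symmetry}

The next lemma is a matrix variant of a convergence criterion of Aizenman and Warzel \cite{AWC}.

\begin{lemma}\label{lem:herglotz}
For each $n$ let $(x_j)$ be a finite random set of real points, let $c_n$ be real, and put $s_n(y)=c_n+\sum_j(x_j-iy)^{-1}$. Suppose that the points converge in law to the sine process of density $1/\pi$, and that for each $\epsilon>0$
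\begin{equation}\label{eq:tailcond}
\lim_{y\to\infty}\limsup_{n\to\infty}\PP(|s_n(y)-i|>\epsilon)=0 .
\end{equation}
Let $\varphi_j$ be independent standard Gaussian vectors in $\FF^r$, independent of the points, and let $\kappa_n\to\kappa>0$. Then
\[
M_n=c_n+\sum_j\frac{\varphi_j\varphi_j^*}{x_j-i\kappa_n}\Rightarrow M,
\]
where the law of $M$ depends only on $\beta,r,\kappa$. Moreover $\im M>0$, and $\langle q,\im M\,q\rangle$ has the law of $\|q\|^2Y_{4\kappa}$ for each $q\in\FF^r$.
\end{lemma}

\begin{proof}
We have
\[
M_n=s_n(y)+\sum_j\left[\frac{\varphi_j\varphi_j^*-1}{x_j-i\kappa_n}+\frac{i(\kappa_n-y)}{(x_j-i\kappa_n)(x_j-iy)}\right].
\]
Consider the terms with $|x_j|>\ell$, and let $X=\sum_{|x_j|>\ell}x_j^{-2}\le2\im s_n(\ell)/\ell$. The first fractions sum to a matrix with conditional mean zero and conditional variance at most $C_rX$. The second fractions contribute at most $|y-\kappa_n|X$. So by Eq.~(\ref{eq:tailcond}), $M_n$ equals $i$ plus the terms with $|x_j|\le\ell$, up to an error which vanishes in probability when $n\to\infty$, then $\ell\to\infty$, then $y\to\infty$. For fixed $\ell$ and $y$, the retained terms converge in law to the same sum over the sine process. Thus the laws of $M_n$ are a Cauchy sequence, and their limit does not depend on the approximating points.

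The same truncation shows that $\im M$ has the law of $\sum_j\kappa\varphi_j\varphi_j^*/(x_j^2+\kappa^2)$, summed over the sine process. This gives the last two claims.
\end{proof}

The matrix $M$ has a symmetry which is hidden in the Gaussian ensembles but exact in the circular ensembles. Passing between the two is a familiar device in scattering theory \cite{Brouwer}.

\begin{lemma}\label{lem:sym}
Let $T$ be a real symmetric $r\times r$ matrix and $J=(1+T^2)^{1/2}$. Then $M'=T-J(M+T)^{-1}J$ has the same law as $M$.
\end{lemma}

\begin{proof}
The law of $M$ is invariant under orthogonal conjugation, so we may take $T$ diagonal. Put $S=(M+i)^{-1}(M-i)$. From
\[
M'\mp i=J(M+T)^{-1}(M\mp i)(T\mp i)J^{-1}
\]
we get $(M'+i)^{-1}(M'-i)=DSD$, where $D=(T-i)J^{-1}$ is diagonal and unitary. It suffices to show that $DSD$ and $S$ have the same law for every such $D$.

Let $U$ be an $n\times n$ COE or CUE matrix, with eigenvalues $e^{i\theta_j}$. We use these standard facts \cite{Mehta}: the eigenvectors are Haar distributed over $\FF$ and independent of the eigenvalues; the points $x_j=n\tan(\theta_j/2)$ converge to the sine process of density $1/\pi$; and $\EE|\tr U^k|^2\le2n$ for $k\ge1$. Let $w=(n-y)/(n+y)$, and let $\Phi_n$ be the upper left $r\times r$ block of $(U+w)(U-w)^{-1}$. We have
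\[
i\,\frac{e^{i\theta_j}+w}{e^{i\theta_j}-w}=\frac{iy}n+\Big(1-\frac{y^2}{n^2}\Big)\frac{n}{x_j-iy}.
\]
The average over $j$ of the left side is $i(1+\frac2n\sum_{k\ge1}w^k\tr U^{-k})$. It has mean $i$ and variance at most $2/y$. So Eq.~(\ref{eq:tailcond}) holds with $c_n=0$. The first $r$ components of the $j$-th eigenvector can be represented as $(\sum_k\varphi_k\varphi_k^*)^{-1/2}\varphi_j$. Lemma \ref{lem:herglotz} and the law of large numbers give $i\Phi_n\Rightarrow M$ when $y\to\kappa$.

Write $U^*$ in blocks $Q_{11},Q_{12},Q_{21},Q_{22}$, with $Q_{11}$ of size $r\times r$. By the Schur complement formula,
\[
\Phi_n=(1+S_n)(1-S_n)^{-1},\qquad S_n=wQ_{11}+w^2Q_{12}(1-wQ_{22})^{-1}Q_{21},
\]
and so $S_n\Rightarrow S$. The map $U^*\mapsto(D\oplus1)U^*(D\oplus1)$ preserves both circular ensembles and sends $S_n$ to $DS_nD$.
\end{proof}

\subsection{Independence from the Self-Energy}

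We use bulk universality at fixed energy, in the form given in Corollary 2.6 of Ref.~\cite{EKS}, which builds on Ref.~\cite{LSY}. Suppose that $\|A\|$ is bounded as $N\to\infty$, and let $\varrho_N$ be the density given by the matrix Dyson equation for $V-A$. If $\varrho_N(E)\ge c$, then all correlation functions of the eigenvalues, centered at $E$ and multiplied by $N\varrho_N(E)$, converge weakly to those of the sine process of unit density. The result also covers minors of order $N-r$.

The functions $\varrho_N$ are H\"older continuous uniformly in $N$ (Proposition 2.2 of Ref.~\cite{AEK}). If $\|A\|_\HS$ is bounded they converge weakly, and therefore uniformly, to the semicircle. The sine process is determined by its correlation functions. So in that case, for any $E_N\to E$, the eigenvalues $\lambda_j$ satisfy
\begin{equation}\label{eq:sine}
x_j=N\mu(\lambda_j-E_N)\ \Rightarrow\ \text{the sine process of density }1/\pi .
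\end{equation}
The difference $E_N-E$ has been absorbed into $A$.

\begin{lemma}\label{lem:univ}
Let $N\to\infty$ with $\|A\|_\HS\le\Lambda$ and $v\in\FF^N\setminus\{0\}$. Let $z=E_N+i\eta$, where $\eta\ge0$, $E_N\to E\in(-2,2)$ and $4N\mu\eta\to g\ge0$. Then
\[
\frac{\|G(z)v\|^2}{4\mu^2N\|v\|_A^2}\Rightarrow Z_g .
\]
\end{lemma}

Here $m$, $\mu$ and the norm refer to $E$. Replacing $E$ by an energy which tends to $E$ changes the left side by a factor $1+o(1)$.

\begin{proof}
Suppose first that $g>0$. Since $\eta\|Gv\|^2=\im\langle v,Gv\rangle$, we must show that $\im\langle v,Gv\rangle/(\mu\|v\|_A^2)\Rightarrow Y_g$. By invariance of $V$ and the Lanczos procedure, we may assume that $v=e_1$ and that $A$ is real and tridiagonal.

Fix $r_0$. There is an $r\le r_0$ with $|A_{r,r+1}|\le\Lambda/\sqrt{r_0}$. Deleting this entry and its transpose leaves $\tilde A=A_1\oplus A_2$, with $A_1$ of size $r\times r$. The corresponding resolvent $\tilde G$ satisfies
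\[
G_{11}-\tilde G_{11}=A_{r,r+1}\big(\tilde G_{1r}G_{r+1,1}+\tilde G_{1,r+1}G_{r1}\big).
\]
By (\ref{eq:entries}) this is $O(r_0^{-1/2})$ in probability, uniformly in $N$. Also $\|e_1\|_A\ge1/(1+\Lambda)$, and $\|e_1\|_A-\|e_1\|_{\tilde A}=O(r_0^{-1/2})$. Since $r_0$ is arbitrary, it suffices to prove the claim for $\tilde A$. Passing to a subsequence, we may assume that $r$ is constant and that $A_1$ converges.

The upper left $r\times r$ block of $\tilde G$ is $(V'-A_1-z-X^*G'X)^{-1}$. Here $V'$ is the corresponding block of $V$, which tends to zero in probability, $X$ is the off-diagonal block of $V$, and $G'$ is the resolvent of the remaining minor of $V-\tilde A$. The matrix $X$ is Gaussian and independent of $G'$. In the eigenbasis of the minor,
\[
X^*G'X=\mu\sum_j\frac{\varphi_j\varphi_j^*}{x_j-iN\mu\eta},
\]
with $x_j$ as in Eq.~(\ref{eq:sine}). Lemma \ref{lem:local} verifies Eq.~(\ref{eq:tailcond}) with $c_n=-\re m/\mu$. Hence Lemma \ref{lem:herglotz} gives $X^*G'X\Rightarrow\re m+\mu M$, with $\kappa=g/4$.

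Since $-E=2\re m$, the block of $\tilde G$ converges in law to $-\mu^{-1}(M+T)^{-1}$, where $T=(A_1-\re m)/\mu$. By Lemma \ref{lem:sym}, its imaginary part has the law of $\mu^{-1}J^{-1}(\im M)J^{-1}$. Finally $\mu J=|A_1-\bar m|$, so
\[
\im\tilde G_{11}\Rightarrow\mu^{-1}\|J^{-1}e_1\|^2\,Y_g=\mu\|e_1\|_{A_1}^2\,Y_g .
\]

Now let $g=0$, fix $\delta>0$, and put $z'=E_N+i\delta/N$. For large $N$ the spectral theorem gives
\[
1\le\frac{\|G(z)v\|^2}{\|G(z')v\|^2}\le1+\frac{\delta^2\|G(E_N)\|^2}{N^2}.
\]
By Eq.~(\ref{eq:APSSS}) the right side tends to one in probability as $\delta\to0$, uniformly in $N$. Since $Z_{4\mu\delta}\to Z_0$ almost surely, the claim follows from the first case.
\end{proof}

\section{Calculation of the Moments of $Y_g$}\label{app:Y}

Here we prove Lemma \ref{lem:Y}. We use the proof of Lemma \ref{lem:sym} with $r=1$ and $\kappa=g/4$. It shows that $Y_g$ is the limit in law of
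\begin{equation}\label{eq:poisson}
Y^{(n)}=\re\Phi_n=\frac{1-|S_n|^2}{|1-S_n|^2}
\end{equation}
when $w=e^{-\epsilon/2}$ and $n\epsilon\to g$. It also shows that $S_n$ and its limit $S$ are rotation invariant, with $|S|<1$.

\subsection{The Mean Logarithm}

Let $Q_n=|S_n|^2/(1-|S_n|^2)$. Averaging Eq.~(\ref{eq:poisson}) over the phase of $S_n$ gives
\begin{equation}\label{eq:phase}
\ell_n:=\EE\ln Y^{(n)}=-\EE\ln(1+Q_n),\qquad
\EE(Y^{(n)})^2=1+2\EE Q_n,\qquad
\EE(Y^{(n)})^3\ge\EE(1+Q_n)^2 .
\end{equation}
The same relations hold for $Y_g$ and $S$.

When $n\epsilon$ stays in a compact subset of $(0,\infty)$, the third moment is bounded. Indeed, $Y^{(n)}=\sum_jp_jP_w(\theta_j)$, where the Poisson kernel $P_w$ has bounded integral and is at most $Cn$. The Dirichlet weights $p_j$ are independent of the angles and satisfy $\EE p_ip_jp_k\le Cn^{-3}$. The $k$-point correlation functions of the angles are $O(n^k)$ for $k\le3$ \cite{Mehta}. So $Q_n$ is bounded in $L^2$, and
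\[
\ell_n\to\EE\ln Y_g,\qquad \EE Q_n\to\tfrac12(\EE Y_g^2-1).
\]

Write $S_n=wf_n$, where $f_n$ is the Schur function of the spectral measure of $U$. Killip and Nenciu \cite{KN} proved that the Schur parameters of this measure are independent and rotation invariant, and that the squared modulus of the $k$-th one ($0\le k\le n-2$) has the law $\mathrm{Beta}(1,\beta(n-k-1)/2)$. The Schur algorithm therefore gives, in law and at fixed $w$,
\[
f_n=\frac{\alpha+S_{n-1}}{1+\bar\alpha S_{n-1}},\qquad
1-|f_n|^2=\frac{(1-|\alpha|^2)(1-|S_{n-1}|^2)}{|1+\bar\alpha S_{n-1}|^2}.
\]
Here $\alpha$ is independent of $S_{n-1}$, and $\EE\ln(1-|\alpha|^2)=-2/(\beta(n-1))$.

It follows that $\tilde Q_n=|f_n|^2/(1-|f_n|^2)$ is bounded in $L^2$, and that $\EE\tilde Q_n=\EE Q_{n-1}+O(1/n)$. Also $1-|S_n|^2=(1-|f_n|^2)(1+(1-w^2)\tilde Q_n)$. Taking logarithms, and using $\EE\ln|1+\bar\alpha S_{n-1}|=0$, we obtain
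\[
\ell_n-\ell_{n-1}=-\frac{2}{\beta(n-1)}+\epsilon\,\EE Q_{n-1}+O(\epsilon^2).
\]
Summing over $g_1\le n\epsilon\le g_2$ and letting $\epsilon\to0$ gives
\begin{equation}\label{eq:ode}
\EE\ln Y_{g_2}-\EE\ln Y_{g_1}=\int_{g_1}^{g_2}\Big[\frac{\EE Y_g^2-1}{2}-\frac{2}{\beta g}\Big]dg .
\end{equation}

It remains to compute the variance of $Y_g$. Put $a_j=\kappa/(x_j^2+\kappa^2)$. The Gaussian weights contribute $\frac2\beta\EE\sum_ja_j^2=4/(\beta g)$. The points contribute the variance of $\sum_ja_j$. In units where the density is one, this test function has Fourier transform $e^{-2\kappa|\tau|}$. By the definition of the form factor,
\begin{equation}\label{eq:var}
\EE Y_g^2-1=\frac{4}{\beta g}+2\int_0^\infty F_\beta(\tau)e^{-g\tau}d\tau .
\end{equation}
The two terms proportional to $1/g$ cancel in Eq.~(\ref{eq:ode}). By Eq.~(\ref{eq:phase}), $0\le-\EE\ln Y_g\le\frac12(\EE Y_g^2-1)$, which vanishes as $g\to\infty$. Letting $g_2\to\infty$ proves part (i).

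\subsection{The Fractional Moments}

Conditionally on $|S|$, the variable $Y_g$ is a Poisson kernel at a uniformly distributed angle. Its $s$-th moment is a Legendre function, which is invariant under $s\to1-s$. Thus $\EE Y_g^s$ is convex in $s$ and symmetric about $s=1/2$. This proves part (ii).

Let $Y(x,\kappa)$ be the sum in Eq.~(\ref{eq:Y}) with each $x_j$ replaced by $x_j-x$. Its law does not depend on $x$, and almost surely it is not constant in $x$. For $\kappa'>\kappa$, $Y(0,\kappa')$ is the average of $Y(x,\kappa)$ against a Cauchy density. Jensen's inequality shows that $\EE Y_g^s$ is strictly increasing in $g$ for $0<s<1$. The variables $Y_g^s$ are uniformly integrable because $\EE Y_g=1$. They are continuous in $g$, they tend to $0$ almost surely as $g\to0$, and by Eq.~(\ref{eq:var}) they tend to $1$ in probability as $g\to\infty$. This proves part (iii).

For $\beta=2$ the law of $Y_g$ was found in Refs.~\cite{EP,Been}, and we include a short proof. Let $t>0$, $\kappa'=\sqrt{\kappa^2+t\kappa}$, $w=(n-\kappa)/(n+\kappa)$ and $w'=(n-\kappa')/(n+\kappa')$. Integrating over the Gaussian weights in Lemma \ref{lem:herglotz}, with the CUE points, gives
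\[
\EE e^{-tY_g}=\lim_{n\to\infty}\EE\prod_j\frac{x_j^2+\kappa^2}{x_j^2+\kappa'^2}
=\lim_{n\to\infty}\Big(\frac{n+\kappa}{n+\kappa'}\Big)^{2n}\,\EE\frac{|\det(1-wU)|^2}{|\det(1-w'U)|^2}.
\]
The last average is known to equal $[(1-ww')^2-w^{2n}(w-w')^2]/[(1-w^2)(1-w'^2)]$ \cite{BG}. Hence, with $a=2\kappa=g/2$,
\[
\EE e^{-tY_g}=e^{-2\kappa'}\Big[\cosh a+\frac12\Big(\frac\kappa{\kappa'}+\frac{\kappa'}\kappa\Big)\sinh a\Big].
\]
The formula $\int_0^\infty y^{\nu-1}e^{-py-q/y}dy=2(q/p)^{\nu/2}\mathsf K_\nu(2\sqrt{pq})$ shows that this is the Laplace transform of the density
\[
\sqrt{\frac a{8\pi}}\;y^{-3/2}e^{-a(y+1/y)/2}\Big[2\cosh a+\Big(y+\frac1y-\frac1a\Big)\sinh a\Big].
\]
Integrating $\sqrt y$ against this density with the same formula gives part (iv). \qed

\begin{thebibliography}{99}
\bibitem{Wegner} F. J. Wegner, Phys. Rev. B \textbf{19}, 783 (1979).
\bibitem{KP} A. M. Khorunzhy and L. A. Pastur, Commun. Math. Phys. \textbf{153}, 605 (1993).
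\bibitem{Sack} V. E. Sacksteder IV, \emph{Existence of a phase with finite localization length in the double scaling limit of N-orbital models}, arXiv:2101.12394.
\bibitem{PSSS} R. Peled, J. Schenker, M. Shamis, and S. Sodin, \emph{On the Wegner orbital model}, Int. Math. Res. Not. \textbf{2019}, 1030.
\bibitem{TYY} S. K. Truong, F. Yang, and J. Yin, \emph{On the localization length of finite-volume random block Schr\"odinger operators}, arXiv:2503.11382.
\bibitem{Drogin} R. Drogin, arXiv:2508.05802 and arXiv:2608.22543.
\bibitem{Yin} J. Yin, \emph{The localization scale of the block Anderson model in one dimension at arbitrary coupling and volume}, arXiv:2611.09776.
\bibitem{Grabsch} A. Grabsch, arXiv:2611.34455.
\bibitem{KS} A. Klein and C. Sadel, Math. Nachr. \textbf{285}, 5 (2012).
\bibitem{Shamis} M. Shamis, \emph{Resonant delocalization on the Bethe strip}, arXiv:1304.4461.
\bibitem{AW} M. Aizenman and S. Warzel, J. Eur. Math. Soc. \textbf{15}, 1167 (2013).
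\bibitem{AL} A. Aggarwal and P. Lopatto, arXiv:2503.08949.
\bibitem{Efetov} K. B. Efetov, Sov. Phys. JETP \textbf{65}, 360 (1987); \emph{Supersymmetry in Disorder and Chaos} (Cambridge University Press, 1997).
\bibitem{Zirn} M. R. Zirnbauer, Phys. Rev. B \textbf{34}, 6394 (1986).
\bibitem{AAT} R. Abou-Chacra, P. W. Anderson, and D. J. Thouless, J. Phys. C \textbf{6}, 1734 (1973).
\bibitem{BL} P. Bougerol and J. Lacroix, \emph{Products of Random Matrices with Applications to Schr\"odinger Operators} (Birkh\"auser, 1985).
\bibitem{Mehta} M. L. Mehta, \emph{Random Matrices}, 3rd ed. (Elsevier, 2004); P. J. Forrester, \emph{Log-Gases and Random Matrices} (Princeton University Press, 2010).
\bibitem{EP} K. B. Efetov and V. N. Prigodin, Phys. Rev. Lett. \textbf{70}, 1315 (1993).
\bibitem{Been} C. W. J. Beenakker, Phys. Rev. B \textbf{50}, 15170 (1994).
\bibitem{SSF} D. V. Savin, H.-J. Sommers, and Y. V. Fyodorov, JETP Lett. \textbf{82}, 544 (2005).
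\bibitem{AZ} J. Arenz and M. R. Zirnbauer, arXiv:2611.24515.
\bibitem{APSSS} M. Aizenman, R. Peled, J. Schenker, M. Shamis, and S. Sodin, \emph{Matrix regularizing effects of Gaussian perturbations}, Commun. Contemp. Math. \textbf{19}, 1750028 (2017).
\bibitem{AM} M. Aizenman and S. Molchanov, Commun. Math. Phys. \textbf{157}, 245 (1993).
\bibitem{SW} B. Simon and T. Wolff, Commun. Pure Appl. Math. \textbf{39}, 75 (1986).
\bibitem{JL} V. Jak\v si\'c and Y. Last, Invent. Math. \textbf{141}, 561 (2000).
\bibitem{AWC} M. Aizenman and S. Warzel, Probab. Theory Relat. Fields \textbf{163}, 61 (2015).
\bibitem{Brouwer} P. W. Brouwer, Phys. Rev. B \textbf{51}, 16878 (1995).
\bibitem{EKS} L. Erd\H{o}s, T. Kr\"uger, and D. Schr\"oder, \emph{Random matrices with slow correlation decay}, Forum Math. Sigma \textbf{7}, e8 (2019).
\bibitem{LSY} B. Landon, P. Sosoe, and H.-T. Yau, Adv. Math. \textbf{346}, 1137 (2019).
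\bibitem{AEK} O. H. Ajanki, L. Erd\H{o}s, and T. Kr\"uger, Probab. Theory Relat. Fields \textbf{173}, 293 (2019).
\bibitem{KN} R. Killip and I. Nenciu, \emph{Matrix models for circular ensembles}, Int. Math. Res. Not. \textbf{2004}, 2665.
\bibitem{BG} D. Bump and A. Gamburd, Commun. Math. Phys. \textbf{265}, 227 (2006).
\end{thebibliography}

\end{document}
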